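\documentclass[leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{theorem}

\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ahat}{\hat{A}}
\newcommand{\zz}{\mathbf{0}''}
\newcommand{\cat}{{}^\frown}
\newcommand{\res}{{\restriction}}

\title{The sets automorphic to complete sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harrington and Soare proved that every almost prompt set is automorphic, in the lattice $\E$ of computably enumerable sets, to a Turing complete set, and that some noncomputable sets are not. We determine exactly which sets are. We introduce the \emph{abrupt} sets, defined by a $\Sigma^0_5$ condition, and show that a set is automorphic to a complete set if and only if it is abrupt. So this question is arithmetical, although membership in an orbit can be $\Sigma^1_1$-complete. It follows that every noncomputable $\D$-hhsimple set and every low$_2$ simple set is automorphic to a complete set.
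\end{abstract}
\maketitle

\section{Introduction}

Let $\E$ be the lattice of computably enumerable (c.e.) sets under inclusion. Two sets are \emph{automorphic} if an automorphism of $\E$ takes one to the other, and the sets automorphic to $A$ form the \emph{orbit} of $A$. The position of $A$ in $\E$ guarantees that $A$ is Turing incomplete, as Post hoped it might, exactly when the orbit of $A$ contains no complete set. This leads to the following question. It motivates the classification of the $\D$-maximal sets by Cholak, Gerdes and Lange \cite{Dmax}, and Cholak \cite{survey} lists it as one of the main open problems about $\E$.

\begin{question}\label{Q:complete}
Which c.e.\ sets are automorphic to complete sets?
\end{question}

Several sufficient conditions are known. The maximal sets \cite{Soare74}, the hemimaximal sets \cite{DS} and the Herrmann sets \cite{CDHe} each form an orbit with a complete member. Cholak, Downey and Stob \cite{CDS} showed that every promptly simple set is automorphic to a complete set, and Harrington and Soare \cite{HS96} extended this to the \emph{almost prompt} sets. In the other direction, Harrington and Soare \cite{HS91} found a definable property of noncomputable sets that implies incompleteness, and further such properties appear in \cite{tardy}.

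These results do not meet. Some maximal sets are not almost prompt \cite{HS98}, so almost promptness is not invariant. Even among the $\D$-maximal sets, Question~\ref{Q:complete} is left open in \cite{Dmax} for four of the ten Types. Moreover, Cholak, Downey and Harrington \cite{CDH} built a set whose orbit has a $\Sigma^1_1$-complete index set, which raised the possibility that there is no concrete answer at all.

\begin{question}[see \cite{survey}]\label{Q:arith}
Is it an arithmetical question whether a c.e.\ set is automorphic to a complete set?
\end{question}

For simple sets the answer is yes, because automorphic simple sets are $\Delta^0_6$-automorphic \cite{CH08}. In this paper we answer both questions for all c.e.\ sets.

\begin{definition}\label{D:abrupt}
Let $A$ be c.e. A \emph{lag} for $A$ is a sequence $(N_e)_{e\in\omega}$ of c.e.\ sets such that $W_e-A\subseteq^* N_e$ for all $e$. The lag is \emph{computable} (\emph{$\Delta^0_3$}) if an index for $N_e$ can be computed from $e$ (with oracle $\zz$). A pair of numbers $(x,y)$ is \emph{$n$-linked} if $x\notin A$, $y\in A$ and, for all $e<n$,
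\[
x\in W_e\implies y\in W_e
\qquad\text{and}\qquad
y\in N_e\implies x\in W_e .
\]
The set $A$ is \emph{abrupt} if it has a computable lag with an $n$-linked pair for every $n$.
\end{definition}

Think of $N_e$ as a slow copy of $W_e$ that may skip elements of $A$. In a linked pair, $y$ reaches the position where $x$ rests forever and then falls into $A$, and the slow copies record no step in between. The definition is modeled on almost promptness. The difference is that each $N_e$ runs at its own speed and may make finitely many errors.

\begin{theorem}\label{T:main}
For a c.e.\ set $A$, the following are equivalent.
\begin{enumerate}
\item $A$ is automorphic to a complete set.
\item $A$ is abrupt.
\item $A$ is $\Delta^0_3$-automorphic to a complete set.
\end{enumerate}
In particular, $\{e\mid W_e\text{ is automorphic to a complete set}\}$ is $\Sigma^0_5$.
\end{theorem}

The proof uses two published theorems, stated in \S\ref{S:background}, and is otherwise self-contained. In \S\ref{S:abrupt} we show that complete sets are abrupt. In \S\ref{S:invariant} we show that abruptness is preserved by all automorphisms, however complex. In \S\ref{S:orbits} we assemble the proof of Theorem~\ref{T:main}, apply it to $\D$-hhsimple sets and to low$_2$ simple sets, and list some questions. The construction of the automorphism is given last, in \S\ref{S:build}.

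\section{Background and definitions}\label{S:background}

Our notation follows \cite{Soare87}. Sets named by capital letters are c.e.\ unless the context says otherwise. We call $S$ a \emph{split} of $Z$ if $S\subseteq Z$ and both $S$ and $Z-S$ are c.e. We write $V\backslash W=\bigcup_s(V_s-W_s)$. Then $V-W\subseteq V\backslash W\subseteq V$, and $(V\backslash W)\cap W$ is a split of $W$. By the \emph{reduction principle}, any two c.e.\ sets have disjoint c.e.\ subsets with the same union.

An automorphism of $\E$ preserves computability and finiteness. It is $\Delta^0_3$ if $\zz$ can find an index for the image of $W_e$, up to a finite difference. We often use two facts about a $\Sigma^0_3$ relation $P$. First, $\zz$ can enumerate $P$, and hence search for a member of it. Second, there are uniformly c.e.\ sets $Y_{z,k}$ such that $P(z)$ holds iff some $Y_{z,k}$ is infinite.

\subsection{Almost prompt sets}
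Let $(X_m)_{m\in\omega}$ list all finite unions of differences of c.e.\ sets. Obtain $X_{m,s}$ by replacing each $W_e$ in the expression for $X_m$ by $W_{e,s}$. A set $A$ is \emph{almost prompt} if there is a nondecreasing computable function $h$ such that, whenever $X_m=\overline{A}$, we have $X_{m,s}\cap A_{h(s)}\neq\emptyset$ for some $s$.

\begin{theorem}[Harrington and Soare \cite{HS96}]\label{T:HS}
Every almost prompt set is $\Delta^0_3$-automorphic to a complete set.
\end{theorem}

\subsection{Automorphisms and splits}
For splits $S$ and $S'$ of $Z$, write $S=_{\mathcal R}S'$ if their symmetric difference is a computable subset of $Z$. Modulo this relation, every automorphism acts on the splits of $Z$ in a $\Delta^0_3$ way.

\begin{theorem}[Cholak and Harrington \cite{CH03}]\label{T:CH}
Let $\Phi$ be an automorphism of $\E$ and let $Z$ be c.e. There is a partial $\zz$-computable function that takes each index of a split $S$ of $Z$ to an index of a split $\hat S$ of $\Phi(Z)$ with $\hat S=_{\mathcal R}\Phi(S)$.
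\end{theorem}

\section{Abrupt sets}\label{S:abrupt}

\subsection{Crossings}
It is convenient to replace linked pairs by their limits. A \emph{prime filter} is a collection $p\subseteq\E$ that contains $\omega$ but not $\emptyset$, contains $V\cap W$ iff it contains both $V$ and $W$, and contains $V\cup W$ iff it contains at least one of them.

\begin{definition}
A \emph{crossing} of $A$ is a pair of prime filters $p\subseteq q$ with $A\in q-p$. It is \emph{linked}, for a given lag, if $N_e\in q$ implies $W_e\in p$ for all $e$.
\end{definition}

\begin{lemma}\label{L:basic}
Let $(p,q)$ be a crossing of $A$.
\begin{enumerate}
\item[(i)] If $S$ is a split of a member of $p$, then $S\in p$ iff $S\in q$. In particular, $p$ and $q$ have the same computable members.
\item[(ii)] Neither $p$ nor $q$ contains a computable subset of $A$ or a finite set. In particular, $A$ is not computable.
\item[(iii)] If $V\in p$ and $V-A\subseteq^*V'$, then $V'\in p$.
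\item[(iv)] Let $r$ be $p$ or $q$. Given finitely many c.e.\ sets, infinitely many numbers belong to exactly those of the sets that are in $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) One half of the splitting is in $p$, hence in $q$, and $q$ cannot contain both halves.

(ii) A computable subset of $A$ in $q$ would be in $p$, and then $A\in p$. If $F\in q$ were finite, $F\cap A$ would be such a subset.

(iii) The set $V$ is covered by $V'$, $A$ and a finite set.

(iv) Otherwise the intersection of the given sets in $r$ is covered by the given sets outside $r$ and a finite set.
\end{proof}

\begin{lemma}\label{L:compact}
Fix a lag for $A$ and a c.e.\ set $G$. There is a linked crossing $(p,q)$ with $G\notin q$ iff for every $n$ there is an $n$-linked pair $(x,y)$ with $y\notin G$. In particular, $A$ is abrupt iff some computable lag for $A$ has a linked crossing.
\end{lemma}

\begin{proof}
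Given $(p,q)$ and $n$, apply Lemma~\ref{L:basic}(iv) to the sets $A$, $G$, $W_e$ and $N_e$ for $e<n$, obtaining $x$ from $p$ and $y$ from $q$. Conversely, given pairs $(x_n,y_n)$, fix a nonprincipal ultrafilter $\mathcal U$ on $\omega$. Put $W\in p$ iff $\{n\mid x_n\in W\}\in\mathcal U$, and define $q$ in the same way from the $y_n$. For the last statement take $G=\emptyset$.
\end{proof}

\subsection{Simplifying lags}

\begin{lemma}\label{L:delta3}
If some $\Delta^0_3$ lag for $A$ has a linked crossing, then $A$ is abrupt.
\end{lemma}

\begin{proof}
Let $\nu\le_T\zz$ give indices for the lag, so $N_e=W_{\nu(e)}$. Choose uniformly c.e.\ sets such that $\nu(e)=j$ iff $Y_{e,\langle j,k\rangle}$ is infinite for some $k$. Enumerate $x$ into $N'_e$ at stage $s$ if there is a least $\langle j,k\rangle\le s$ with $|Y_{e,\langle j,k\rangle,s}|>x$ and, for this pair, $x\in W_{e,s}\cap W_{j,s}$.

Fix $e$, and let $\langle j,k\rangle$ be least with $Y_{e,\langle j,k\rangle}$ infinite. For almost all $x$, this pair is the one used for $x$ from some stage on, and that stage is computable from $x$. Hence $N'_e=^*(W_e\cap N_e)\cup R$ for a computable $R\subseteq W_e$. So $(N'_e)$ is a computable lag. Let $(p,q)$ be linked for $(N_e)$, and suppose $N'_e\in q$. Then $N_e\in q$ or $R\in q$, and in either case $W_e\in p$.
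\end{proof}

\subsection{Complete sets}

\begin{lemma}\label{L:complete}
Every complete set $B$ is abrupt.
\end{lemma}

\begin{proof}
The $n$-state of $z$ at stage $s$ is $\{e<n\mid z\in W_{e,s}\}$. We enumerate a set $E$. It has a witness $w=\langle n,\mathcal S,j\rangle$ for each $n$, each set $\mathcal S$ of $n$-states and each $j$. Put $w$ into $E$ at the first stage $s\ge w$ at which $\{j\}^{B_s}_s(w)\downarrow=0$ and every $z\notin B_s$ below the use has its $n$-state in $\mathcal S$.

Fix $j$ with $E=\{j\}^B$. Whenever a witness $\langle n,\mathcal S,j\rangle$ enters $E$, the set $B$ must later change below the use. So there is a nondecreasing computable $h$ such that, if the witness enters at stage $s$, the change happens by stage $h(s)$. Define a computable lag by
\[
N_e=\bigcup_t\,(W_{e,t}-B_{h(t)}).
\]

Given $n$, let $\mathcal S$ be the set of final $n$-states of elements of $\overline B$. The witness $\langle n,\mathcal S,j\rangle$ enters $E$ at some stage $s$, since otherwise the true computation, with value $0$, would eventually cause it to enter. So there is $y\in B_{h(s)}-B_s$ whose $n$-state at stage $s$ is the final $n$-state of some $x\notin B$. Let $e<n$. If $x\in W_e$, then $y\in W_e$. If $y\in N_e$, then $y\in W_{e,t}-B_{h(t)}$ for some $t$, necessarily with $t<s$, and so $x\in W_e$. Thus $(x,y)$ is $n$-linked.
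\end{proof}

\section{Abruptness is invariant}\label{S:invariant}

An automorphism carries a lag with a linked crossing to another such lag, but the new lag need not be arithmetical. We use Theorem~\ref{T:CH} to find enough of it with $\zz$. That theorem applies only to splits, so we first show how splits can carry information about arbitrary sets.

\subsection{Avoiding splits}
The next notion is a variant of the \emph{supports} of \cite{CH08}.

\begin{definition}
Let $S$ be a split of $Z$. A set $V$ \emph{avoids $S$ over $Z$} if there is a c.e.\ set $N$ with $V-Z\subseteq N$ and $N\cap S=\emptyset$.
\end{definition}

This relation is $\Sigma^0_3$ and is preserved by automorphisms. It depends only on the $=_{\mathcal R}$ class of $S$, since a computable subset of $Z$ can be removed from $N$. The set $Z$ in the next lemma is built like a promptly simple subset of $C$, under a $\Sigma^0_3$ restraint.

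\begin{lemma}\label{L:Z}
Let $C$ be c.e.\ and let $P\subseteq\omega$ be $\Sigma^0_3$. There is a set $Z=W_z\subseteq C$ with the following properties.
\begin{enumerate}
\item[(i)] If $z\in P$, then $Z$ is computable.
\item[(ii)] If $z\notin P$, there are uniformly c.e.\ splits $S_e$ of $Z$ such that $W_e$ avoids $S_e$ over $Z$, and every $V$ that avoids $S_e$ over $Z$ satisfies $V\cap C\subseteq^*W_e\cup Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in P$ iff some $Y_{z,k}$ is infinite. By the Recursion Theorem we may use an index $z$ for $Z$ while enumerating $Z$. Requirement $m=\langle e,v\rangle$ acts at most once. It acts at a stage $s\geq m$ if there is an
\[
x\in (C_s\cap W_{v,s})-(W_{e,s}\cup Z_s)
\]
with $x>|Y_{z,k,s}|$ for all $k\le m$, and it puts the least such $x$ into $Z_{s+1}$.

If $Y_{z,k}$ is infinite, the requirements $m<k$ enumerate finitely many numbers, and no other requirement enumerates $x$ once $|Y_{z,k,s}|\ge x$. This proves (i).

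Let $S_e=\bigcup_s\bigl(Z_{s+1}-(Z_s\cup W_{e,s})\bigr)$. This is a split of $Z$, and $\bigcup_s(W_{e,s}-Z_s)$ witnesses that $W_e$ avoids it. Suppose that $z\notin P$ and that $W_v$ witnesses that $V$ avoids $S_e$. Requirement $\langle e,v\rangle$ never acts, as it would put an element of $W_v$ into $S_e$. Its restraint is bounded, so $C\cap W_v\subseteq^*W_e\cup Z$. Since $V-Z\subseteq W_v$, (ii) follows.
\end{proof}

\subsection{Transferring a lag}

\begin{theorem}\label{T:invariant}
If $A$ is automorphic to an abrupt set, then $A$ is abrupt.
\end{theorem}

\begin{proof}
Let $\Phi(A)=B$, and let $(N'_i)$ be a computable lag for $B$ with a linked crossing. We may replace $N'_i$ by $N'_i\backslash B$. Then $G_i=B-N'_i$ is a split of $B$ with an index computable from $i$, and $W_i$ avoids $G_i$ over $B$. For a linked crossing $(p',q')$ of $B$, Lemma~\ref{L:basic}(iii) shows that $N'_i\in q'$ iff $W_i\in p'$. So $G_i\in q'$ iff $W_i\notin p'$.

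Let $\K$ be the set of crossings of $A$ that $\Phi$ takes to linked crossings of $B$. It is a nonempty closed subset of $2^{\E}\times2^{\E}$, and hence compact. Put $V_i=\Phi^{-1}(W_i)$. By Theorem~\ref{T:CH}, $\zz$ can find splits $H_i=_{\mathcal R}\Phi^{-1}(G_i)$ of $A$. Then $V_i$ avoids $H_i$ over $A$ and, by Lemma~\ref{L:basic}(ii),
\begin{equation}\label{E:H}
H_i\in q\iff V_i\notin p\qquad\text{for all }(p,q)\in\K.
\end{equation}

Call a split $H$ of $A$ \emph{large} if $H\in q$ for all $(p,q)\in\K$. Largeness is a $\Sigma^0_3$ property of splits. Indeed, $\zz$ can find a split $G=_{\mathcal R}\Phi(H)$ of $B$. By Lemma~\ref{L:compact}, $H$ is large iff there is an $n$ such that every $n$-linked pair $(x,y)$ for $B$ has $y\in G$. Being $n$-linked is $\Delta^0_2$, so this condition is $\Sigma^0_3$.

We now define a $\Delta^0_3$ lag for $A$. Given $e$, we use $\zz$ to search for a number $i=i(e)$ and a c.e.\ set $N_e$ such that
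\begin{equation}\label{E:N}
W_e-A\subseteq N_e\qquad\text{and}\qquad N_e\cap H_i=\emptyset,
\end{equation}
and such that $(e,i)$ passes a $\Sigma^0_3$ test, described below. The test will be passed whenever $V_i=W_e$, so the search halts. We will then find $(p,q)\in\K$ such that
\begin{equation}\label{E:goal}
W_e\notin p\implies H_{i(e)}\in q\qquad\text{for all }e.
\end{equation}
By \eqref{E:N} and \eqref{E:goal}, $(p,q)$ is linked for $(N_e)$, and Lemma~\ref{L:delta3} finishes the proof. There are two cases.

\smallskip
\emph{Case 1: for every $(p,q)\in\K$, every member of $p$ has a computable subset in $p$.}
The test is that $(R\cap A)\cup H_i$ is large for some computable $R\subseteq W_e$.

Suppose $V_i=W_e$. By \eqref{E:H} and the case hypothesis, each $(p,q)\in\K$ has $H_i\in q$ or has $R\in q$ for some computable $R\subseteq W_e$. By compactness, finitely many sets $R$ suffice, and their union shows that the test is passed.

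Now take any $(p,q)\in\K$. If $W_e\notin p$, then no computable $R\subseteq W_e$ is in $q$, by Lemma~\ref{L:basic}(i). The test therefore gives $H_{i(e)}\in q$, which is \eqref{E:goal}.

\smallskip
\emph{Case 2: there are $(p_0,q_0)\in\K$ and $C\in p_0$ such that no computable subset of $C$ is in $p_0$.}
Fix $c$ with $V_c=C$. Apply Lemma~\ref{L:Z} to $C$ and the $\Sigma^0_3$ set
\[
P=\{z\mid ((W_z\backslash A)\cap A)\cup H_c\text{ is large}\},
\]
obtaining $Z=W_z$. If $z\in P$, then $Z$ is a computable subset of $C$, so $Z\notin p_0$ and hence $Z\notin q_0$. Also $H_c\notin q_0$ by \eqref{E:H}. This contradicts $z\in P$.

So $z\notin P$, and there is $(p,q)\in\K$ with $H_c\notin q$ and $W_z\backslash A\notin q$. By \eqref{E:H} and Lemma~\ref{L:basic}(iii),
\[
C\in p\qquad\text{and}\qquad Z\notin p.
\]
Let the splits $S_e$ be as in Lemma~\ref{L:Z}(ii). The test is that $V_i$ avoids $S_e$ over $Z$. It is passed if $V_i=W_e$. To see that it is $\Sigma^0_3$, apply Theorem~\ref{T:CH} to $Z$. With $\zz$ we can find $\hat S_e=_{\mathcal R}\Phi(S_e)$, and the test says exactly that $W_i$ avoids $\hat S_e$ over $\Phi(Z)$.

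Finally, suppose $W_e\notin p$. The test gives $V_{i(e)}\cap C\subseteq^*W_e\cup Z$. Since $p$ contains $C$ and contains neither $W_e$ nor $Z$, we have $V_{i(e)}\notin p$. So \eqref{E:goal} follows from \eqref{E:H}.
\end{proof}

\section{The orbits that contain complete sets}\label{S:orbits}

The remaining ingredient is proved in \S\ref{S:build}.

\begin{theorem}\label{T:build}
Every abrupt set is $\Delta^0_3$-automorphic to an almost prompt set.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Lemma~\ref{L:complete} and Theorem~\ref{T:invariant} show that (1) implies (2). Theorems~\ref{T:build} and~\ref{T:HS} show that (2) implies (3), and (3) trivially implies (1).

For the last statement, the containment $W_e-A\subseteq^*N_e$ is $\Sigma^0_3$, and the existence of an $n$-linked pair is $\Sigma^0_2$. So it is $\Pi^0_4$ to say that a given index describes a computable lag with $n$-linked pairs for all $n$. Hence abruptness is $\Sigma^0_5$.
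\end{proof}

\subsection{$\D$-hhsimple sets}
A set $A$ is \emph{$\D$-hhsimple} \cite{HK} if for every $W$ there are c.e.\ sets $W'$ and $D$ with
\[
D\cap A=\emptyset,\qquad W\cup W'\cup A=\omega,\qquad W\cap W'\subseteq A\cup D.
\]
The $\D$-maximal sets are special cases, so the next corollary covers all ten Types of \cite{Dmax}.

\begin{corollary}
Every noncomputable $\D$-hhsimple set is automorphic to a complete set.
\end{corollary}

\begin{proof}
Given $W=W_e$, take $W'$ and $D$ as above. By reduction, there is a computable $R\subseteq W_e$ with $\overline R\subseteq W'\cup A$, and then $W_e-A\subseteq R\cup D$. With $\zz$, search for a computable $R\subseteq W_e$ and a c.e.\ $D$ disjoint from $A$ that satisfy this last containment, and let $N_e=R\cup D$. Every crossing $(p,q)$ is linked for this lag. Indeed $D\notin q$, so $N_e\in q$ implies $R\in q$ and hence $W_e\in p$.

It remains to see that $A$ has a crossing. For each $n$ there are $x\notin A$ and $y\in A$ such that $y$ lies in every $W_e$, $e<n$, that contains $x$. Otherwise $\overline A$ would be a finite union of finite intersections of c.e.\ sets. The ultrafilter limit of these pairs, taken as in Lemma~\ref{L:compact}, is a crossing. Now apply Lemma~\ref{L:delta3} and Theorem~\ref{T:main}.
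\end{proof}

\subsection{Low$_2$ simple sets}
There is a low$_2$ simple set that is not almost prompt \cite{tardy}. Nevertheless, all such sets are abrupt.

\begin{corollary}
If $A$ is simple and $\{e\mid W_e-A\text{ is finite}\}\le_T\zz$, then $A$ is automorphic to a complete set. In particular, this holds for every low$_2$ simple set.
\end{corollary}

\begin{proof}
Using $\zz$, we define a lag and c.e.\ sets $\omega=C_0\supseteq C_1\supseteq\cdots$ with each $C_e-A$ infinite. If $(C_e\cap W_e)-A$ is infinite, let $C_{e+1}=C_e\cap W_e$ and $N_e=\omega$. Otherwise use reduction to get disjoint sets $C_{e+1}\subseteq C_e$ and $N_e\subseteq W_e$ with union $C_e\cup W_e$. In that case $C_e-A\subseteq^*C_{e+1}$ and $W_e-A\subseteq^*N_e$.

By simplicity there is a $y\in C_n\cap A$, and $(x,y)$ is $n$-linked for almost all $x\in C_n-A$. Apply Lemmas~\ref{L:compact} and~\ref{L:delta3} and Theorem~\ref{T:main}.
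\end{proof}

\subsection{Questions}
Theorem~\ref{T:main} leaves room for sharpening in two ways.

\begin{question}
Is abruptness elementarily definable in $\E$? Is its index set $\Sigma^0_5$-complete?
\end{question}

Our argument does not settle the companion problem in \cite{survey}, which asks whether the orbit of an incomplete set must avoid every nontrivial upper cone.

\section{Building the automorphism}\label{S:build}

\subsection{Construction overview}
We prove Theorem~\ref{T:build}. Fix an abrupt set $A$, a computable lag for $A$, and a linked crossing $(p,q)$.

We use a streamlined form of the $\Delta^0_3$ automorphism method of Harrington and Soare \cite{HS96} and Cholak \cite{Cholak95}, but we assume no familiarity with it. There are two copies of $\omega$, called \emph{side $0$} and \emph{side $1$}, whose elements are \emph{balls}. The set $A$ lives on side $0$, and its image $\Ahat$ is built on side $1$. Each c.e.\ set is listed on each side, and we build a partner for it on the other side.

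To make $\Ahat$ almost prompt, we must put a ball into $\Ahat$ without waiting for it to enter any more of the listed sets on side $1$. This is safe if, on side $0$, matching balls enter $A$ without entering any more of the partners that we build there. The new feature of the construction arranges this. On side $0$ we postpone each enumeration until the lag has recorded our intention to make it, and we withdraw the intention if the ball enters $A$ first.

\subsection{Requirements}
Let $V_0=A$ and $V_{2e+1}=V_{2e+2}=W_e$. Side $i$ \emph{owns} $n$ if $n\equiv i\pmod 2$. We build c.e.\ sets $U^i_n$ on side $i$ with $U^0_0=A$, and we put $\Ahat=U^1_0$. A \emph{state} is a nonempty binary string $\sigma$. A ball on side $i$ has state $\sigma$ if, for all $n<|\sigma|$, it lies in $U^i_n$ exactly when $\sigma(n)=1$. The requirements are as follows.
\begin{enumerate}
\item[$\mathcal R_n$:] If side $i$ owns $n$, then $U^i_n=^*V_n$.
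\item[$\mathcal S_\sigma$:] If only finitely many balls on one side have state $\sigma$, then the same is true on the other side.
\item[$\mathcal P_m$:] If $X_m$ is the complement of $\Ahat$, then for some $s$ an element of $X_{m,s}$ enters $\Ahat$ at stage $s$.
\end{enumerate}

\begin{lemma}\label{L:suffice}
If the requirements are met and $\zz$ can find indices for the $U^i_n$, then Theorem~\ref{T:build} holds.
\end{lemma}

\begin{proof}
The $\mathcal P_m$ make $\Ahat$ almost prompt. We build a bijection $\pi$ from side $0$ to side $1$ by the usual back-and-forth argument \cite{Soare74}. At step $k$, take the least unmatched ball on side $k\bmod 2$. Match it with an unmatched ball on the other side that shares with it a state of the greatest possible length $\le k+1$. Length $1$ is always possible, since $A$ and $\Ahat$ are infinite and coinfinite. So $\pi(A)=\Ahat$.

Fix $n$. At almost every step, the ball chosen first has a state of length $n+1$ that is shared by infinitely many balls on its side, and hence on the other side. Therefore $\pi(U^0_n)=^*U^1_n$. By the $\mathcal R_n$, both $\pi$ and $\pi^{-1}$ take c.e.\ sets to c.e.\ sets, and the induced automorphism is $\Delta^0_3$.
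\end{proof}

\subsection{The tree}
For states of equal length, write $\sigma\le_i\tau$ if $\tau$ is obtained from $\sigma$ by changing some $0$s to $1$s at positions owned by side $i$. We then call $\tau$ an \emph{$i$-extension} of $\sigma$, and it is \emph{proper} if $\tau\ne\sigma$. On side $i$, the listed sets cause $i$-extensions and we are free to make $(1-i)$-extensions. A state $\sigma$ is \emph{dead} if $\sigma(0)=1$, and \emph{live} otherwise.

Computably assign to each $n\ge1$ a pair $(\sigma_n,k_n)$ with $|\sigma_n|\le n$, so that every pair consisting of a state and a number is assigned to some even $n$ and to some odd $n$.

A node $\gamma$ of length $n$ carries a set $M_\gamma$ of states of length $n+1$, and disjoint subsets $F^0_\gamma,F^1_\gamma$ of $M_\gamma$. The node guesses that $M_\gamma$ contains all the states it needs, and that each state in $F^i_\gamma$ has only finitely many balls on side $i$. It is \emph{consistent} if, for $i=0,1$, each state in $F^i_\gamma$ has a proper $i$-extension in $M_\gamma$. The root $\lambda$ has $M_\lambda=\{0,1\}$ and $F^0_\lambda=F^1_\lambda=\emptyset$.

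Only consistent nodes have children. Let $\beta$ be consistent of length $n-1$, and let side $o$ own $n$. The children of $\beta$ are the nodes $\gamma=\beta\cat\langle a,L\rangle$, where $a\in\{\text{yes},\text{no}\}$ and $L\subseteq M_\beta$ is closed under $(1-o)$-extensions within $M_\beta$. We set
\begin{align*}
M_\gamma&=\{\mu\cat0\mid\mu\in M_\beta\}\cup\{\mu\cat1\mid\mu\in L\},\\
F^{1-o}_\gamma&=\{\tau\in M_\gamma\mid\tau\res n\in F^{1-o}_\beta\},\\
F^{o}_\gamma&=\{\tau\in M_\gamma-F^{1-o}_\gamma\mid\tau\res n\in F^{o}_\beta,\text{ or }a=\text{yes and $\tau$ begins with }\sigma_n\}.
\end{align*}
Order the children so that those with $a=\text{yes}$ lie to the left of the others and, for fixed $a$, the child with $L'$ lies to the left of the child with $L$ whenever $L'\supsetneq L$.

\begin{lemma}\label{L:tree}
Let $\beta$, $\gamma$, $n$ and $o$ be as above.
\begin{enumerate}
\item[(i)] If $\tau\in M_\gamma$, $\tau\le_{1-o}\tau'$ and $\tau'\res n\in M_\beta$, then $\tau'\in M_\gamma$.
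\item[(ii)] Each state in $F^{1-o}_\gamma$ has a proper $(1-o)$-extension in $M_\gamma$.
\item[(iii)] If $\tau,\rho\in M_\gamma$, $\tau\le_0\theta$ and $\rho\le_1\theta$, then $\theta\in M_\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) restates the closure of $L$. Part (ii) follows from (i) and the consistency of $\beta$. For (iii), show by induction that each initial segment of $\theta$ is allowed by the corresponding ancestor of $\gamma$. Apply (i) to $\tau$ at odd levels and to $\rho$ at even levels.
\end{proof}

\subsection{The construction}
From stage $x$ on, ball $x$ on each side is located at some node. The \emph{region} of $\gamma$ consists of the balls located at $\gamma$ or at an extension of $\gamma$. A ball never returns to a region that it has left.

A ball may carry a \emph{mark} for any node. Its \emph{$\gamma$-state} is the string of length $|\gamma|+1$ whose bit $m$ is $1$ iff the ball has a mark for $\gamma\res m$. It is \emph{dead} if it has a mark for $\lambda$, and \emph{live} otherwise. At the end of each step below, a ball located at $\gamma$ will have its $\gamma$-state in $M_\gamma$.

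A ball on side $i$ is enumerated into the set $U^i_\gamma$ when its mark for $\gamma$ is \emph{confirmed}. Marks are confirmed as soon as they are made, with one exception: a mark for a node $\gamma$ of odd length that is put on a live ball on side $0$. Let $I_\gamma$ be the c.e.\ set of balls that receive such a mark. By the Recursion Theorem we know indices for the $I_\gamma$, and so we can enumerate the corresponding members $N_\gamma$ of the lag. Thus
\[
I_\gamma-A\subseteq^*N_\gamma,\qquad\text{and}\qquad N_\gamma\in q\implies I_\gamma\in p.
\]

Let $\gamma$ be a node of length $n\ge1$ with parent $\beta$, and let side $o$ own $n$. We use the following terms.
\begin{itemize}
\item The \emph{demands} of $\gamma$ are the pairs $(i,\tau)$ with $\tau\in M_\gamma$, where $i\in\{0,1\}$ if $\gamma$ is consistent and $i=o$ otherwise. They are arranged in a cycle, and one of them is current.
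\item A ball on side $i$ in the region of $\beta$ \emph{fits} the demand $(i,\mu\cat b)$ at stage $s$ if $\mu$ is a $(1-i)$-extension of its $\beta$-state and, in case $i=o$ and $b=1$, the ball is in $V_{n,s}$.
\item A ball is \emph{available} to $\gamma$ if it has never been in the region of $\gamma$, and it is located at $\beta$ or in the region of a sibling to the right of $\gamma$.
\item A node with $a=\text{no}$ is always \emph{ready}. A node with $a=\text{yes}$ that has acted $r$ times is ready if, for each ball $x$ on side $o$ with $k_n<x\le r$, there has been a stage $t\ge r$ at whose end the $\beta$-state of $x$ did not begin with $\sigma_n$.
\end{itemize}

Stage $s$ consists of five steps. Whenever there is a choice, we make the least one.

\smallskip\noindent
\emph{Step 1 (copying).} Place ball $s$ of each side at $\lambda$. Then treat each ball $x$, say on side $i$ and located at $\gamma$, as follows. Mark $x$ for every $\delta\preccurlyeq\gamma$ such that side $i$ owns $|\delta|$ and $x\in V_{|\delta|,s}$. If $i=0$ and $x$ has just become dead, erase its unconfirmed marks. Move $x$ to the longest $\delta\preccurlyeq\gamma$ such that the $\delta$-state of $x$ is in $M_\delta$.

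\smallskip\noindent
\emph{Step 2 (pulling).} Go through the nodes $\gamma$ with $1\le|\gamma|\le s$, by increasing length and from left to right within each length. Let $(i,\tau)$ be the current demand of $\gamma$. The node \emph{acts} if it is ready and some available ball $x$ fits this demand. In that case, move \emph{all} available balls on side $i$ to $\gamma$, add marks to $x$ so that its $\gamma$-state is $\tau$, and pass to the next demand.

\smallskip\noindent
\emph{Step 3 (promptness).} For each $m\le s$ such that $\mathcal P_m$ has not yet acted, look for a node $\gamma$ of length $m$ and a live ball $y\in X_{m,s}$ on side $1$, in the region of $\gamma$, whose $\gamma$-state has a dead $0$-extension in $M_\gamma$. If they exist, $\mathcal P_m$ acts: move $y$ to $\gamma$ and add marks to give it that state.

\smallskip\noindent
\emph{Step 4 (emptying).} While some ball on side $i$, located at $\gamma$, has its $\gamma$-state in $F^{1-i}_\gamma$, add marks to give it a proper $(1-i)$-extension of that state in $M_\gamma$.

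\smallskip\noindent
\emph{Step 5 (confirming).} Suppose a live ball $x$ on side $0$, located at $\gamma$, has an unconfirmed mark for some $\delta\preccurlyeq\gamma$. Take the shortest such $\delta$. If $x\in N_{\delta,s}$, confirm all marks of $x$ for nodes $\preccurlyeq\gamma$. We say that these confirmations are \emph{caused by} $\delta$.

\smallskip
Step 4 is always possible. If $\gamma$ is inconsistent, it holds balls only on the side that owns $|\gamma|$, and Lemma~\ref{L:tree}(ii) applies. Marks are erased from a ball at most once, so every ball has a \emph{final} $\gamma$-state for each $\gamma$.

\begin{lemma}\label{L:up}
Let $\gamma=\beta\cat\langle a,L\rangle$ have length $n$. Suppose Step 1 moves a ball $x$ on side $i$ from the region of $\gamma$ to $\beta$. Then side $i$ owns $n$, $x\in V_{n,s}$, and the $\beta$-state of $x$ is not in $L$.
\end{lemma}

\begin{proof}
The new $\gamma$-state of $x$ has the form $\nu\cat1$ with $\nu\in M_\beta-L$. So it suffices to show that side $i$ owns $n$. Suppose not. We show that $\nu\cat1$ is an $i$-extension of a state in $M_\gamma$, contrary to Lemma~\ref{L:tree}(i).

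If no marks were erased, the previous $\gamma$-state of $x$ will do. Otherwise $i=0$, and the mark for $\gamma$ survived, so it was confirmed in an earlier Step 5. Consider the last time that Step 5 confirmed marks of $x$. The ball was then in the region of $\gamma$, and its $\gamma$-state was some $\rho\in M_\gamma$. The erasure restores the bits of $\rho$ at all odd positions, so $\rho\le_0\nu\cat1$.
\end{proof}

\subsection{The true path}
The true path $f$ starts at $\lambda$ and passes from each node to its leftmost child that acts infinitely often.

\begin{lemma}\label{L:true}
The path $f$ is infinite, and each $\gamma\prec f$ has the following properties.
\begin{enumerate}
\item[(i)] $\gamma$ is consistent.
\item[(ii)] On each side, almost every ball enters the region of $\gamma$, and only finitely many balls leave it.
\item[(iii)] For each $i$ and each $\tau\in M_\gamma$, infinitely many balls on side $i$ are, at some stage when Step 2 reaches length $|\gamma|+1$, in the region of $\gamma$ with a $\gamma$-state $\le_{1-i}\tau$.
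\item[(iv)] If $\tau\in F^i_\gamma$, then only finitely many balls on side $i$ have final $\gamma$-state $\tau$.
\item[(v)] If $\gamma=\beta\cat\langle a,L\rangle$ has length $n$, then $a=\text{yes}$ iff no ball $x>k_n$ on the side owning $n$ has a final $\beta$-state that begins with $\sigma_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the root, (iii) holds on side $0$ because $A$ is infinite and coinfinite, and on side $1$ because new balls are live. The other parts are trivial.

Suppose the lemma holds for $\beta\prec f$ of length $n-1$, and let side $o$ own $n$. Let $a$ be the answer prescribed by (v). A child with answer $a$ becomes ready again after each action, and then stays ready until it acts. If $a=\text{no}$, the children with answer yes act only finitely often. Say that a ball is \emph{seen} to have a property if, at some stage when Step 2 reaches length $n$, it is in the region of $\beta$ and has that property.

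\smallskip
\emph{Claim. Suppose that a child $\gamma'$ with answer $a$, and all children to its left, act only finitely often. Then only finitely many balls are seen to fit the final demand of $\gamma'$, and this demand has the form $(o,\mu\cat1)$.}

Only finitely many balls ever enter the regions of $\gamma'$ and its left siblings. Every other ball in the region of $\beta$ is available to $\gamma'$. If infinitely many balls were seen to fit the demand, $\gamma'$ would therefore act again. By (iii) for $\beta$, infinitely many balls are seen to fit any demand not of the stated form. This proves the Claim.

\smallskip
The child $\beta\cat\langle a,\emptyset\rangle$ has no demand of the form $(o,\mu\cat1)$. So it, or a child to its left, acts infinitely often. Let $\gamma$ be the leftmost child that does. It has answer $a$, say $\gamma=\beta\cat\langle a,L\rangle$. This proves (v), and (iv) follows from (v) and from (iv) for $\beta$.

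Next let $\nu\in M_\beta-L$. We show that only finitely many balls on side $o$ are seen to be in $V_n$ with $\beta$-state $\nu$. Let
\[
L'=L\cup\{\mu\in M_\beta\mid\nu\le_{1-o}\mu\}.
\]
The child $\gamma'=\beta\cat\langle a,L'\rangle$ lies to the left of $\gamma$, so the Claim applies to it. Let $(o,\mu\cat1)$ be its final demand. If $\mu\in L$, then $\gamma$ acts infinitely often on this same demand, so infinitely many balls are seen to fit it, contrary to the Claim. Hence $\nu\le_{1-o}\mu$. The balls in question all fit the demand, so there are only finitely many of them.

A ball that leaves the region of $\gamma$ but stays in the region of $\beta$ does so in one of three ways. It may be pulled by a left sibling of $\gamma$, or moved by $\mathcal P_{n-1}$, or moved to $\beta$ in Step 1. The first two happen finitely often. In the third case, unless the ball leaves the region of $\beta$, it is seen in Step 2 of the same stage. By Lemma~\ref{L:up} and the previous paragraph, this also happens finitely often. So only finitely many balls leave the region of $\gamma$.

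Suppose $\gamma$ is inconsistent. By Lemma~\ref{L:tree}(ii), some $\tau\in F^o_\gamma$ has no proper $o$-extension in $M_\gamma$. The node $\gamma$ gives the state $\tau$ to infinitely many balls on side $o$. Almost all of them never leave its region and are never touched by Step 3. Since $\gamma$ has no children, these balls stay at $\gamma$. By (iv), one of them later changes its $\gamma$-state. As $\tau\notin F^{1-o}_\gamma$, the first change occurs in Step 1, and it leads to a state $\rho\in M_\gamma$. If no marks are erased, $\rho$ is a proper $o$-extension of $\tau$. Otherwise $o=0$, $\tau$ is live and $\rho$ is dead. The state $\theta$ that agrees with $\rho$ at even positions and with $\tau$ at odd positions is then a proper $0$-extension of $\tau$, and $\theta\in M_\gamma$ by Lemma~\ref{L:tree}(iii). Either way we have a contradiction. This proves (i).

So $\gamma$ acts infinitely often on each demand $(i,\tau)$, for both values of $i$, and uses a new ball each time. This gives (iii). Each action pulls all available balls on the relevant side. So every ball that remains in the region of $\beta$ and never enters the region of a left sibling of $\gamma$ enters the region of $\gamma$. This completes the proof of (ii).
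\end{proof}

Put $U^i_n=U^i_{f\res n}$. Since $f\le_T\zz$, indices for these sets can be found with $\zz$. Note that $U^0_0=A$, and that $\Ahat=U^1_\lambda$ is the set of dead balls on side $1$.

\subsection{Meeting the requirements}

\begin{lemma}\label{L:confirmed}
Let $\gamma\prec f$. On each side, the final $\gamma$-state of almost every ball is its state with respect to $U^i_0,\dots,U^i_{|\gamma|}$. If $|\gamma|$ is odd, then $I_\gamma-A\subseteq^*U^0_\gamma$.
\end{lemma}

\begin{proof}
A mark can remain unconfirmed forever only on a ball $x\notin A$ on side $0$. Discarding finitely many balls, assume that $x$ stays in the region of $\gamma$ from some stage on, and that $x\notin I_\delta-N_\delta$ for every $\delta\preccurlyeq\gamma$ of odd length. Suppose a mark of $x$ for a node $\preccurlyeq\gamma$ is never confirmed. Then the node $\delta$ chosen for $x$ in Step 5 is eventually constant, with $\delta\preccurlyeq\gamma$. Since $x\in I_\delta$, we have $x\in N_\delta$. So Step 5 confirms the mark, a contradiction. Both statements follow.
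\end{proof}

\begin{lemma}\label{L:RS}
The requirements $\mathcal R_n$ and $\mathcal S_\sigma$ are met.
\end{lemma}

\begin{proof}
Let side $i$ own $n$. A ball on side $i$ is marked for $f\res n$ only if it is in $V_n$. By Step 1 and Lemma~\ref{L:true}(ii), almost every ball in $V_n$ is so marked. Hence $\mathcal R_n$ is met.

Suppose only finitely many balls on side $i$ have state $\sigma$. By Lemma~\ref{L:confirmed}, we may work with final states along $f$. There is an $n$ owned by side $i$ such that $\sigma_n=\sigma$ and $k_n$ bounds these balls. Then $\gamma=f\res n$ has answer yes, so every state in $M_\gamma$ that begins with $\sigma$ is in $F^0_\gamma\cup F^1_\gamma$.

On side $1-i$, almost every ball stays in the region of $\gamma$, and so has its final $\gamma$-state in $M_\gamma$. Step 4 keeps this state out of $F^i_\gamma$, because every state of a longer node that begins with a member of $F^i_\gamma$ is in that node's set $F^i$. By Lemma~\ref{L:true}(iv), only finitely many balls on this side have a final $\gamma$-state in $F^{1-i}_\gamma$. So only finitely many have state $\sigma$.
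\end{proof}

The next lemma is the only place where we use the linked crossing.

\begin{lemma}\label{L:key}
For each $\gamma\prec f$ there is a live state $\mu\in M_\gamma$ that is the final $\gamma$-state of infinitely many balls on side $0$ and has a dead $0$-extension in $M_\gamma$.
\end{lemma}

\begin{proof}
All balls in this proof are on side $0$. For $m\le|\gamma|$, let $\mu(m)=1$ iff $U^0_m\in p$. Then $\mu$ is live. By Lemmas~\ref{L:basic}(iv) and~\ref{L:confirmed}, it is the final $\gamma$-state of infinitely many balls, and so $\mu\in M_\gamma$.

For $\delta\preccurlyeq\gamma$, let $J_\delta$ be the c.e.\ set of balls that are live and in $U^0_\delta$ at the end of some stage. Since $U^0_\delta-A\subseteq J_\delta\subseteq U^0_\delta$, we have $J_\delta\in p$ iff $\mu(|\delta|)=1$. We claim that
\begin{equation}\label{E:J}
\text{if $|\delta|$ is odd and $J_\delta\in q$, then $J_\delta\in p$.}
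\end{equation}
For $\epsilon\preccurlyeq\delta$ of odd length, let $E_\epsilon$ be the set of balls whose mark for $\delta$ receives a confirmation caused by $\epsilon$. Then $J_\delta$ is the union of the finitely many c.e.\ sets $E_\epsilon$, so some $E_\epsilon$ is in $q$. As $E_\epsilon\subseteq N_\epsilon$ and the crossing is linked, $I_\epsilon\in p$. By Lemma~\ref{L:confirmed}, $I_\epsilon-A\subseteq^*J_\epsilon$, so $J_\epsilon\in p$. Now $E_\epsilon$ is a split of $J_\epsilon$, because at the moment a ball enters $J_\epsilon$ we know whether it is in $E_\epsilon$. By Lemma~\ref{L:basic}(i), $E_\epsilon\in p$. This proves \eqref{E:J}.

Let $T$ be the c.e.\ set of balls that are live and in the region of $\gamma$ at the end of some stage. Then $\overline A\subseteq^*T$, so $T\in p$. Apply Lemma~\ref{L:basic}(iv) to $q$, using $p\subseteq q$ and \eqref{E:J}. We obtain infinitely many $y\in A\cap T$ such that, for all $\delta\preccurlyeq\gamma$,
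\begin{itemize}
\item if $\mu(|\delta|)=1$, then $y\in J_\delta$;
\item if $\mu(|\delta|)=0$ and $|\delta|$ is odd, then $y\notin J_\delta$.
\end{itemize}
Take such a $y$ that never leaves the region of $\gamma$. Consider its $\gamma$-state at the end of the Step 1 in which it becomes dead. This state is in $M_\gamma$. The unconfirmed marks of $y$ have just been erased, so the state agrees with $\mu$ at every odd position. It has a $1$ wherever $\mu$ does. Hence it is a dead $0$-extension of $\mu$.
\end{proof}

\begin{lemma}\label{L:P}
The requirements $\mathcal P_m$ are met.
\end{lemma}

\begin{proof}
Let $\gamma=f\res m$, and take $\mu$ from Lemma~\ref{L:key}. By Lemmas~\ref{L:confirmed} and~\ref{L:RS}, infinitely many balls on side $1$ have final $\gamma$-state $\mu$. Choose one, $y$, that stays in the region of $\gamma$. Since $\mu$ is live, $y\notin\Ahat$. If $X_m$ is the complement of $\Ahat$, then $y\in X_{m,s}$ for all large $s$. So $\gamma$ and $y$ eventually satisfy the conditions of Step 3, and $\mathcal P_m$ acts. Its action meets the requirement.
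\end{proof}

Lemmas~\ref{L:suffice}, \ref{L:RS} and~\ref{L:P} prove Theorem~\ref{T:build}, and with it Theorem~\ref{T:main}.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{Cholak95}
P.~Cholak, \emph{Automorphisms of the lattice of recursively enumerable sets}, Mem. Amer. Math. Soc. \textbf{113} (1995), no.~541.

\bibitem{survey}
P.~Cholak, \emph{Some recent research directions in the computably enumerable sets}, in: The Incomputable, Springer, 2017; arXiv:1312.5979.

\bibitem{CDH}
P.~Cholak, R.~Downey and L.~Harrington, \emph{On the orbits of computably enumerable sets}, J. Amer. Math. Soc. \textbf{21} (2008), 1105--1135.

\bibitem{CDHe}
P.~Cholak, R.~Downey and E.~Herrmann, \emph{Some orbits for $\E$}, Ann. Pure Appl. Logic \textbf{107} (2001), 193--226.

\bibitem{CDS}
P.~Cholak, R.~Downey and M.~Stob, \emph{Automorphisms of the lattice of recursively enumerable sets: promptly simple sets}, Trans. Amer. Math. Soc. \textbf{332} (1992), 555--570.

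\bibitem{tardy}
P.~Cholak, P.~Gerdes and K.~Lange, \emph{On $n$-tardy sets}, Ann. Pure Appl. Logic \textbf{163} (2012), 1252--1270.

\bibitem{Dmax}
P.~Cholak, P.~Gerdes and K.~Lange, \emph{$\D$-maximal sets}, J. Symbolic Logic \textbf{80} (2015), 1182--1210; arXiv:1401.1266.

\bibitem{CH03}
P.~Cholak and L.~Harrington, \emph{Isomorphisms of splits of computably enumerable sets}, J. Symbolic Logic \textbf{68} (2003), 1044--1064.

\bibitem{CH08}
P.~Cholak and L.~Harrington, \emph{Extension theorems, orbits, and automorphisms of the computably enumerable sets}, Trans. Amer. Math. Soc. \textbf{360} (2008), 1759--1791.

\bibitem{DS}
R.~Downey and M.~Stob, \emph{Automorphisms of the lattice of recursively enumerable sets: orbits}, Adv. Math. \textbf{92} (1992), 237--265.

\bibitem{HS91}
L.~Harrington and R.~I.~Soare, \emph{Post's program and incomplete recursively enumerable sets}, Proc. Nat. Acad. Sci. U.S.A. \textbf{88} (1991), 10242--10246.

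\bibitem{HS96}
L.~Harrington and R.~I.~Soare, \emph{The $\Delta^0_3$-automorphism method and noninvariant classes of degrees}, J. Amer. Math. Soc. \textbf{9} (1996), 617--666.

\bibitem{HS98}
L.~Harrington and R.~I.~Soare, \emph{Codable sets and orbits of computably enumerable sets}, J. Symbolic Logic \textbf{63} (1998), 1--28.

\bibitem{HK}
E.~Herrmann and M.~Kummer, \emph{Diagonals and $\D$-maximal sets}, J. Symbolic Logic \textbf{59} (1994), 60--72.

\bibitem{Soare74}
R.~I.~Soare, \emph{Automorphisms of the lattice of recursively enumerable sets. Part I: Maximal sets}, Ann. of Math. (2) \textbf{100} (1974), 80--120.

\bibitem{Soare87}
R.~I.~Soare, \emph{Recursively Enumerable Sets and Degrees}, Springer, 1987.

\end{thebibliography}

\end{document}
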